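\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{qst}{Question}

\numberwithin{equation}{section}

\newcommand{\Tr}{\mathop{\mathrm{Tr}}}

\begin{document}

\title{Linear Weingarten Ovaloids Need Not Be Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Liebmann (1900) and S\"uss (1929), an ovaloid on which one
of the mean curvatures is constant is a sphere. For surfaces, the
conclusion remains valid under any linear relation between the mean and
Gauss curvatures. In higher dimension it has been proved only under
ellipticity or sign conditions on the relation. We show that it fails
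without such conditions: for every $n\ge 3$, there is a nonempty open set
of linear relations each of which is satisfied by a real analytic ovaloid
in $\mathbb{R}^{n+1}$ that has no umbilic points. Equivalently, a smooth
convex body of positive curvature can have linearly dependent area measures
without being a ball. The examples are obtained from saddle-shaped
solutions of a non-elliptic Monge--Amp\`ere equation on the sphere.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{History of the problem}

Characterizations of the sphere by its curvature are among the oldest
results of global differential geometry. By an \emph{ovaloid} we mean the
boundary of a convex body in $\mathbb{R}^{n+1}$ that is smooth and has
positive principal curvatures $\kappa=(\kappa_1,\ldots,\kappa_n)$.
Liebmann \cite{Lie00} showed that an ovaloid in $\mathbb{R}^3$ of constant
mean curvature or constant Gauss curvature is a sphere. S\"uss \cite{Sus29}
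obtained the same conclusion in any dimension when one of the elementary
symmetric functions $\sigma_1(\kappa),\ldots,\sigma_n(\kappa)$ is constant.

These hypotheses are instances of a \emph{linear Weingarten relation}
\begin{equation}
\label{eq:lw}
	a_0+a_1\sigma_1(\kappa)+\cdots+a_n\sigma_n(\kappa)=0,
\end{equation}
where $a_0,\ldots,a_n$ are constants, not all zero. Such relations have a
direct meaning in convex geometry. Let $r_i=1/\kappa_i$ be the principal
radii, viewed as functions of the outer normal. Up to normalization,
$\sigma_j(r)=\sigma_{n-j}(\kappa)/\sigma_n(\kappa)$ is the density of the
area measure $S_j(K,\cdot\,)$ of the enclosed body $K$, and this measure is
the first variation of the intrinsic volume $V_{j+1}$ \cite[Chapters 4
and 5]{Sch14}. Thus the following three statements are equivalent:
\begin{enumerate}[a.]
\item $\partial K$ satisfies a linear Weingarten relation.
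\item The measures $S_0(K,\cdot\,),\ldots,S_n(K,\cdot\,)$ are linearly
dependent.
\item $K$ is a critical point of a nontrivial linear combination of
$V_1,\ldots,V_{n+1}$.
\end{enumerate}

For $n=2$, it is classical that only balls have these properties. An
ovaloid in $\mathbb{R}^3$ has an umbilic point, and this forces the
relation to be either elliptic, so that the results of Chern \cite{Che45}
and Hopf \cite{Hop51} apply, or of the degenerate form
$(\kappa_1-c)(\kappa_2-c)=0$, which describes tubes and spheres.

In higher dimension, the reflection method of Alexandrov \cite{Ale62}
treats elliptic relations. Integral formulas treat relations that equate a
nonnegative combination of mean curvatures of low order to one of higher
order; see Stong \cite{Sto60}, Kohlmann \cite{Koh98}, and Kwong, Lee and
Pyo \cite{KLP18}. Unlike the two-dimensional theorem, each of these results
restricts the coefficients. They leave open the following:

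\begin{qst}
Is every ovaloid that satisfies a relation \eqref{eq:lw} a sphere?
\end{qst}

To our knowledge, the answer has not been known for any $n\ge 3$.

\subsection{Setting and results}

We will show that \emph{the answer is negative for every $n\ge 3$}. For
example, for every sufficiently large $R$ the relation
\begin{equation}
\label{eq:ex3}
	1-R\,\sigma_1(\kappa)+(R^2+1)\,\sigma_2(\kappa)
	-(R^3+3R)\,\sigma_3(\kappa)=0
\end{equation}
holds both on the sphere of radius $R$ in $\mathbb{R}^4$ and on a real
analytic ovaloid that is not a sphere. The examples persist under small
changes of the coefficients, so they do not rest on an algebraic
coincidence. Precise statements are given in section \ref{sec:main}.

\subsection{Some key ideas}

Passing to a parallel hypersurface adds a constant to all principal radii,
and so turns one linear Weingarten relation into another. We may therefore
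forget about convexity, solve a convenient equation for a function $f$ on
the sphere, and restore convexity at the end by adding a large constant to
$f$. Martinez-Maure \cite{MM01} used this device to disprove a different
conjectured characterization of the sphere. Our choice of equation is
$$
	\det D^2f=\pm\Tr D^2f,
$$
where $D^2f:=\nabla^2f+fI$ and $\nabla^2$ is the covariant Hessian on
$S^n$.

Hypersurfaces of revolution yield no examples (Example \ref{ex:rev}).
Instead we impose symmetry under a product of two orthogonal groups and
apply a shooting argument to the resulting ordinary differential equation,
following the approach of Hsiang \cite{Hsi82} and Hsiang, Teng and Yu
\cite{HTY83} to constant mean curvature. The difficulty is that our
equation is not elliptic along the solutions of interest, and its leading
coefficient could vanish before the profile curve closes up. This is ruled
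out by a pair of identities (Lemma \ref{lem:ident}) that hold for every
linear Weingarten relation. For the above equation they become
monotonicity formulas.

\subsection{Organization of this paper}

Section \ref{sec:main} states the results and compares them with earlier
examples. Section \ref{sec:ode} reduces the problem to a planar system.
Section \ref{sec:model} contains the estimates for the model equation, and
section \ref{sec:proof} completes the proof.

\section{Nonspherical linear Weingarten ovaloids}
\label{sec:main}

\subsection{Main results}

From now on we fix $n\ge 3$ and integers
$$
	1\le k\le l,\qquad k+l=n-1.
$$
A function or hypersurface is called \emph{invariant} if it is preserved by
the action of $O(k+1)\times O(l+1)$ on
$\mathbb{R}^{n+1}=\mathbb{R}^{k+1}\times\mathbb{R}^{l+1}$.

\begin{thm}[\textbf{Nonspherical ovaloids}]
\label{thm:main}
There is a nonempty open set of coefficient vectors $(a_0,\ldots,a_n)$ for
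which \eqref{eq:lw} is satisfied both by a sphere and by an invariant real
analytic ovaloid in $\mathbb{R}^{n+1}$ without umbilic points.
\end{thm}

This will be deduced from an existence theorem on the sphere. Let
$\mathcal{P}$ be the linear span of the polynomials
$\sigma_0=1,\sigma_1,\ldots,\sigma_n$ in $n$ variables. Its elements are
exactly the symmetric polynomials that are affine in each variable. For
$\Phi\in\mathcal{P}$ and a symmetric matrix $A$, we write $\Phi(A)$ for the
value of $\Phi$ at the eigenvalues of $A$. Our \emph{model equation} is
given by
$$
	\Phi_0:=(-1)^l\sigma_n-\sigma_1.
$$

\begin{thm}[\textbf{Saddle solutions}]
\label{thm:saddle}
There exist a neighborhood $\mathcal{U}\subset\mathcal{P}$ of $\Phi_0$ and
a constant $\Lambda>0$ with the following property. For every
$\Phi\in\mathcal{U}$, there is an invariant real analytic function
$f:S^n\to\mathbb{R}$ such that
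$$
	\Phi(D^2f)=0,\qquad -\Lambda I\le D^2f\le\Lambda I,
$$
and such that $D^2f$ has both a positive and a negative eigenvalue at every
point.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $R>\Lambda$, let $\Phi\in\mathcal{U}$, and let $f$ be given by Theorem
\ref{thm:saddle}. Then $h:=R+f$ satisfies $D^2h=RI+D^2f>0$. Hence $h$ is
the support function of a real analytic ovaloid whose principal radii
$r_1,\ldots,r_n$ are the eigenvalues of $D^2h$ \cite[section 2.5]{Sch14}.
At every point one radius is larger than $R$ and another is smaller, so
there are no umbilics.

Define $a_0,\ldots,a_n$ by the polynomial identity
$$
	\Phi(r_1-R,\ldots,r_n-R)=\sum_{j=0}^n a_j\,\sigma_{n-j}(r).
$$
The left side vanishes on the ovaloid, and dividing by $\sigma_n(r)$ gives
\eqref{eq:lw}. As $\Phi\mapsto(a_0,\ldots,a_n)$ is a linear isomorphism, it
maps open sets to open sets. Finally,
$\lambda\mapsto\Phi_0(\lambda I)=(-1)^l\lambda^n-n\lambda$ has a simple
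zero at $0$. Thus $\Phi(\lambda I)=0$ for some $|\lambda|<R$ whenever
$\Phi$ is close to $\Phi_0$, and the sphere of radius $R+\lambda$ satisfies
the same relation.
\end{proof}

For $\Phi=\Phi_0$ the relation obtained in this way is
$$
	\prod_{i=1}^n(1-R\kappa_i)=
	(-1)^l\{\sigma_{n-1}(\kappa)-nR\,\sigma_n(\kappa)\},
$$
which is \eqref{eq:ex3} when $n=3$. The construction will show that on a
dense open set the ovaloid has three distinct principal curvatures, of
multiplicities $k,1,l$. Different choices of $k$ therefore give ovaloids
that are not similar.

\subsection{Examples and prior work}

Nonspherical examples were known when either smoothness or convexity is
dropped. Every cap body of the unit ball in $\mathbb{R}^3$ satisfies
$S_1=S_2$, cf.\ \cite[section 7.6]{Sch14}, and the immersed spheres of
\cite{Hsi82,HTY83} have constant mean curvature. There are also
nonspherical ovaloids of revolution on which the ratio of the principal
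curvatures is constant \cite{Hop51}. Such a relation is not of the form
\eqref{eq:lw}, and the following computation explains why this type of
symmetry is of no use for our question.

\begin{example}
\label{ex:rev}
Consider an ovaloid of revolution, and let $\theta\in(0,\pi)$ be the angle
between the normal and the axis. The principal radii are a simple radius
$r_0$ and a radius $r$ of multiplicity $n-1$, and they satisfy
$r'=(r_0-r)\cot\theta$. Suppose $\Phi(r_0,r,\ldots,r)=0$ for some nonzero
$\Phi\in\mathcal{P}$, and set $P(r):=\Phi(r,\ldots,r)$. Then
$$
	\frac{d}{d\theta}\{P(r)\sin^n\theta\}=
	n\sin^{n-1}\theta\cos\theta\,
	\Big\{P(r)+\frac{r_0-r}{n}P'(r)\Big\}=0,
$$
as the last expression in braces equals $\Phi(r_0,r,\ldots,r)$. Letting
$\theta\to 0$ shows that $P(r)\equiv 0$. So $r$ is constant, and the
ovaloid is a sphere.
\end{example}

When $n=3$, the model equation states that the front with support function
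$f$ has constant negative scalar curvature at its regular points. Okayasu
\cite{Oka89} studied this condition under the same symmetry in order to
construct a complete noncompact hypersurface. The solution needed here is
a closed front with singularities.

\begin{rem}
We do not determine all relations that admit nonspherical solutions. In
particular, we do not decide whether $\sigma_2(D^2f)=-1$ has a solution on
$S^3$. For odd $f$, that is the problem of Nakajima on bodies of constant
width and constant brightness in $\mathbb{R}^4$, cf.\ \cite{HH07}, which
this paper does not settle.
\end{rem}

\section{Reduction to a planar system}
\label{sec:ode}

In this section $\Phi\in\mathcal{P}$ is arbitrary.

\subsection{Invariant functions}

For $u=(u',u'')\in S^n\subset\mathbb{R}^{k+1}\times\mathbb{R}^{l+1}$, let
$t:=|u''|^2$. Invariant functions on $S^n$ are functions of $t\in[0,1]$,
and a function that is real analytic on the closed interval $[0,1]$ is real
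analytic on $S^n$. A dot denotes the derivative with respect to $t$.

\begin{lem}
\label{lem:eig}
Suppose that smooth functions $x,y,z$ on $(0,1)$ satisfy
\begin{equation}
\label{eq:codazzi}
	2(1-t)\,\dot x=x-z,\qquad 2t\,\dot y=-(y+z).
\end{equation}
Then $f:=(1-t)x-ty$ satisfies $\dot f=-\frac12(x+y)$, and the eigenvalues
of $D^2f$ are $x$ \textup{(}$k$ times\textup{)}, $-y$ \textup{(}$l$
times\textup{)}, and $z$.
\end{lem}

\begin{proof}
The formula for $\dot f$ is immediate from \eqref{eq:codazzi}. With
$t=\sin^2\theta$, the metric of $S^n$ is
$d\theta^2+\cos^2\theta\,g_{S^k}+\sin^2\theta\,g_{S^l}$. Thus the
eigenvalues of $D^2f$ along $S^k$ and $S^l$ are
$$
	f-f_\theta\tan\theta=f-2t\dot f=x,\qquad
	f+f_\theta\cot\theta=f+2(1-t)\dot f=-y.
$$
The remaining eigenvalue is $f_{\theta\theta}+f$. Differentiating the first
identity gives $2(1-t)\dot x=x_\theta\cot\theta=x-(f_{\theta\theta}+f)$, so
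this eigenvalue equals $z$.
\end{proof}

As $\Phi$ is affine in its first variable, there are polynomials $V,W$ such
that
$$
	\Phi(z,\underbrace{x,\ldots,x}_{k},\underbrace{-y,\ldots,-y}_{l})
	=V(x,y)\,z-W(x,y).
$$
We define
\begin{equation}
\label{eq:FG}
	F:=Vx-W,\qquad G:=Vy+W,\qquad\mbox{so that}\qquad F+G=(x+y)V.
\end{equation}
In the region $V>0$, the equation $\Phi=0$ reads $z=W/V$, and
\eqref{eq:codazzi} becomes
\begin{equation}
\label{eq:sys}
	2(1-t)\,\dot x=\frac{F}{V},\qquad 2t\,\dot y=-\frac{G}{V}.
\end{equation}
By a \emph{solution} we always mean a solution of \eqref{eq:sys} with values
in $\{V>0\}$, and we then write $z:=W/V$ and $f:=(1-t)x-ty$. Our task is to
find a solution that is analytic on all of $[0,1]$.

\subsection{Two identities}

The special form of $\Phi$ enters through the next lemma. Subscripts denote
partial derivatives.

\begin{lem}
\label{lem:ident}
We have $F_x=(k+1)V$ and $G_y=(l+1)V$. Along any solution,
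\begin{align}
\label{eq:idG}
	\frac{d}{dt}\big\{t^{\frac{l+1}{2}}G\big\}
	&=t^{\frac{l+1}{2}}G_x\,\dot x,\\
\label{eq:idF}
	\frac{d}{dt}\big\{(1-t)^{\frac{k+1}{2}}F\big\}
	&=(1-t)^{\frac{k+1}{2}}F_y\,\dot y.
\end{align}
\end{lem}

\begin{proof}
The polynomial $F$ is obtained from $\Phi$ by setting $k+1$ variables equal
to $x$ and the others equal to $-y$. By symmetry, the derivative of $\Phi$
in each of these $k+1$ variables equals $V$, so $F_x=(k+1)V$. Likewise $-G$
is obtained by setting $l+1$ variables equal to $-y$ and the others equal to
$x$, so $G_y=(l+1)V$. Therefore \eqref{eq:sys} yields
$$
	G_y\,\dot y=-\frac{l+1}{2t}\,G,\qquad
	F_x\,\dot x=\frac{k+1}{2(1-t)}\,F,
$$
and the identities follow from the chain rule.
\end{proof}

\subsection{The endpoints}

The system \eqref{eq:sys} is singular at $t=0$ and $t=1$. Lemma
\ref{lem:ident} turns it into a Volterra equation at both points.

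\begin{lem}
\label{lem:end}
Let $(x_0,y_0)$ be a point at which $V>0$.
\begin{enumerate}[a.]
\item If $G(x_0,y_0)=0$, there is a unique solution for small $t>0$ that
tends to $(x_0,y_0)$ as $t\to 0$. It is analytic at $t=0$, and depends
continuously on the initial point and on $\Phi$.
\item Any solution that tends to $(x_0,y_0)$ as $t\to 1$ is analytic at
$t=1$.
\end{enumerate}
\end{lem}

\begin{proof}
As $G_y=(l+1)V>0$, the pair $(x,G)$ is an analytic coordinate system near
$(x_0,y_0)$. In these coordinates, let
$$
	A(t,x,G):=\frac{F}{2(1-t)V},\qquad B(t,x,G):=G_x\,A,
$$
where $G_x$ still denotes the derivative at fixed $y$. Both functions are
analytic for $t$ near $0$. By \eqref{eq:sys} and \eqref{eq:idG}, a solution
that tends to $(x_0,y_0)$ as $t\to 0$ satisfies
\begin{equation}
\label{eq:volterra}
\begin{aligned}
	x(t)&=x_0+t\int_0^1 A(\tau t,x(\tau t),G(\tau t))\,d\tau,\\
	G(t)&=t\int_0^1\tau^{\frac{l+1}{2}}
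	B(\tau t,x(\tau t),G(\tau t))\,d\tau.
\end{aligned}
\end{equation}
In particular, such a solution can exist only if $G(x_0,y_0)=0$. In that
case, every continuous solution of \eqref{eq:volterra} solves
\eqref{eq:sys}.

Because of the factor $t$, the right side of \eqref{eq:volterra} is a
contraction on a small closed ball around the constant $(x_0,0)$ in
$C([0,\delta];\mathbb{R}^2)$ when $\delta$ is small. The same is true in
the space of bounded holomorphic functions on the disc $|t|<\delta$. This
gives existence, uniqueness and analyticity. The contraction is locally
uniform in the initial point and in $\Phi$, which gives continuous
dependence and proves part \textit{a}.

We have also shown that any solution with a limit in $\{V>0\}$ as $t\to 0$
is analytic at $0$. Part \textit{b} follows by the same argument, as
\eqref{eq:sys} and Lemma \ref{lem:ident} are unchanged when
$(t,x,y,k,l,F,G)$ is replaced by $(1-t,y,x,l,k,G,F)$.
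\end{proof}

Away from the endpoints the system is regular. Continuous dependence
therefore holds on every compact interval $[0,t_1]\subset[0,1)$ on which
the solution exists.

\subsection{Monotone trajectories}

Let $\mathcal{D}\subseteq(0,\infty)^2$ be an open set on which $F_y>0$ and
$G_x>0$. Consider the solution of Lemma \ref{lem:end}(\textit{a}) that
starts at a point $(x_0,y_0)\in\mathcal{D}$ with $G=0$ and $V>0$; note that
$F>0$ there by \eqref{eq:FG}. Its \emph{exit time} is the largest $T\le 1$
such that the solution exists on $[0,T)$ and takes values in
$\mathcal{D}\cap\{F>0\}$.

\begin{lem}
\label{lem:mono}
In this situation the following hold.
\begin{enumerate}[a.]
\item On $(0,T)$ we have $\dot x>0$, $\dot y<0$, and $-y<z<x$.
\item The function $(x+y)\sqrt{1-t}$ is decreasing on $[0,T)$, and
\begin{equation}
\label{eq:speed}
	|\dot y|\le\frac{x+y}{2t}\le\frac{x_0+y_0}{2t\sqrt{1-t}}.
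\end{equation}
\item If $T<1$, the solution extends beyond $T$. At time $T$, either it
lies on $\partial\mathcal{D}$, or $F=0$ and $\frac{d}{dt}F<0$.
\item If $T=1$ and $x$ is bounded, the solution is analytic on $[0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
As $F>0$, we have $\dot x>0$. By \eqref{eq:idG}, the function
$t^{(l+1)/2}G$ is strictly increasing. Thus $G>0$ and $\dot y<0$ on
$(0,T)$, and $-y<z<x$ follows from \eqref{eq:codazzi}. This proves
\textit{a}. Part \textit{b} follows as
$2(1-t)(\dot x+\dot y)<x-z<x+y$ and $2t|\dot y|=y+z<x+y$.

Now suppose that $x$ is bounded on $[0,T)$, which is automatic by
\textit{b} if $T<1$. By monotonicity, the solution has a limit as $t\to T$.
At this limit we have $x+y>0$ and $F\ge 0$, and also $G>0$ since
$t^{(l+1)/2}G$ is increasing. Hence $V>0$ at the limit by \eqref{eq:FG}.

If $T=1$, Lemma \ref{lem:end}(\textit{b}) yields \textit{d}. If $T<1$, the
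solution extends beyond $T$. If moreover it lies in $\mathcal{D}$ at time
$T$, then $F=0$ there by the definition of $T$. In this case $\dot x=0$, so
$\frac{d}{dt}F=F_y\dot y=-F_yG/(2TV)<0$.
\end{proof}

\section{The model equation}
\label{sec:model}

Throughout this section $\Phi=\Phi_0$. Writing $p:=x^ky^l$, we have
$$
	V=p-1,\qquad z=\frac{kx-ly}{p-1},
$$
$$
	F=xp-(k+1)x+ly,\qquad G=yp-(l+1)y+kx.
$$
Thus $F_y\ge l$ and $G_x\ge k$ on the whole quadrant, and we take
$\mathcal{D}=(0,\infty)^2$.

On the ray $x=sy$, the equation $G=0$ reads $p=l+1-ks$. The admissible
initial points are therefore
$$
	y_0(s):=\bigg(\frac{l+1-ks}{s^k}\bigg)^{\frac{1}{k+l}},\qquad
	x_0(s):=s\,y_0(s),\qquad 0<s<\frac{l}{k}.
$$
We denote the corresponding exit time by $T(s)$. We will show that the
trajectories behave differently at the two ends of the parameter range, and
that they stay away from the axis $y=0$ in between.

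Two observations will be used repeatedly. First, $p>1$ along any solution,
so that $x+y>1$ up to the exit time and the exit cannot occur on
$\partial\mathcal{D}$. Second, the two expressions
$F=x(p-1)+(ly-kx)=x(p-k-1)+ly$ show that
\begin{equation}
\label{eq:exit}
	\mbox{if }T<1,\quad\mbox{then}\quad
	x>y,\quad x>1,\quad p<k+1\quad\mbox{at time }T.
\end{equation}
Here $x>y$ uses $k\le l$, and $x>1$ follows from $x>y$ and $p>1$.

\subsection{Trajectories that exit}

\begin{lem}
\label{lem:exit}
We have $T(s)<1$ for all $s$ sufficiently close to $l/k$.
\end{lem}

\begin{proof}
As $s\to l/k$, the initial point tends to the point $(x_*,y_*)$ at which
$p=1$ and $kx=ly$. Since $F(x_*,y_*)=0$, we have $F(x_0,y_0)\to 0$.

Suppose that $T(s)=1$ along a sequence $s\to l/k$, and let $(x_1,y_1)$ be
the position at time $\frac12$. These points are bounded by Lemma
\ref{lem:mono}(\textit{b}). Integrating \eqref{eq:idF} over $[0,\frac12]$
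and using $F_y\ge l$ gives
$$
	F(x_1,y_1)+l\,(y_0-y_1)\le 2^{\frac{k+1}{2}}F(x_0,y_0)\to 0.
$$
Both terms on the left are positive, so $y_1\to y_*$ and $F(x_1,y_1)\to 0$.
The derivative of $F(\,\cdot\,,y_*)$ is $(k+1)(x^ky_*^l-1)$, so $x_*$ is
its only zero in $[0,\infty)$. Hence $x_1\to x_*$. On the other hand,
\eqref{eq:codazzi} gives
$$
	2(\dot x-\dot y)\ge 2(1-t)\dot x-2t\dot y=x+y>1,
$$
so that $(x_1-x_0)+(y_0-y_1)\ge\frac14$. This is a contradiction.
\end{proof}

\subsection{Trajectories that escape}

The main estimate concerns the other end of the parameter range. In view of
\eqref{eq:exit}, we aim to show that $p$ rises above $k+1$ before $x$
overtakes $y$, and stays there.

\begin{prop}
\label{prop:escape}
For all sufficiently small $s>0$, we have $T(s)=1$ and $x(t)\to\infty$ as
$t\to 1$.
\end{prop}

\begin{proof}
Let $\delta:=x_0(s)=f(0)$, which tends to $0$ as $s\to 0$. We assume
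$\delta<\frac14$, and write $\rho:=x/y$.

\medskip

\textbf{Step 1.} We show that $f$ vanishes at a time $t_0\le 2\delta$, and
that $T>\frac12$.

As $\dot f=-\frac12(x+y)<-\frac12$, any time $t<T$ with $f(t)\ge 0$
satisfies $t\le 2\delta<\frac12$. At such a time, Lemma
\ref{lem:mono}(\textit{b}) gives
$$
	t\sqrt{1-t}\,(x(t)+y(t))\le\int_0^t(x+y)\,d\tau\le 2\delta,
$$
so that $x=f+t(x+y)\le(1+2\sqrt2)\delta<1$. By \eqref{eq:exit}, the
trajectory cannot exit while $f\ge 0$. Thus $f(t_0)=0$ for some $t_0<T$ with
$t_0\le 2\delta$. After this time $f\le 0$, that is,
\begin{equation}
\label{eq:rho1}
	\rho\le\frac{t}{1-t}\qquad\mbox{for }t_0\le t<T.
\end{equation}
In particular $x\le y$ as long as $t_0\le t\le\frac12$, so $T>\frac12$ by
\eqref{eq:exit}.

\medskip

\textbf{Step 2.} We improve \eqref{eq:rho1}. A direct computation from
\eqref{eq:codazzi} gives
$$
	\frac{d}{dt}\log\big\{(1+\rho)\sqrt{1-t}\big\}
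	=\frac{(y+z)\,f}{2t(1-t)\,y\,(x+y)},
$$
which is nonpositive for $t\ge t_0$. As $1+\rho(t_0)=(1-t_0)^{-1}$, we
obtain
\begin{equation}
\label{eq:rho2}
	1+\rho\le\frac{1}{\sqrt{(1-t_0)(1-t)}}
	\qquad\mbox{for }t_0\le t<T.
\end{equation}
For $t_0\le t\le 1-t_0$ we have
$\sqrt t+\sqrt{1-t}\ge\sqrt{t_0}+\sqrt{1-t_0}>(1-t_0)^{-1/2}$, where the
last inequality holds because $0<t_0<\frac12$. Therefore
\begin{equation}
\label{eq:rho3}
	(1-t)\rho^2<t\qquad\mbox{for }t_0\le t\le 1-t_0,\quad t<T.
\end{equation}

\medskip

\textbf{Step 3.} We show that $T>1-t_0$ and that $p>k+1$ on
$[\frac12,1-t_0]$, provided $\delta$ is small.

At any time at which $z\le x-\frac lky$, we have $y+z\le x$ and hence
\begin{equation}
\label{eq:logp}
	2\frac{d}{dt}\log p=\frac{k(x-z)}{(1-t)x}-\frac{l(y+z)}{ty}
	\ge l\bigg(\frac{1}{(1-t)\rho}-\frac{\rho}{t}\bigg).
\end{equation}
By the formula for $z$, this applies whenever $p=k+1$, and also whenever
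both $p\le k+1$ and $x\le y$.

Suppose that $p\le k+1$ on all of $[t_0,\frac12]$. By \eqref{eq:rho1}, the
inequality \eqref{eq:logp} holds on this interval with right side at least
$l(\frac1t-\frac{1}{1-t})$. Integrating and using $p(t_0)>1$ gives
$$
	2\log(k+1)\ge l\log\frac{1}{4t_0(1-t_0)},
$$
which is false for small $\delta$. So $p>k+1$ at some time in
$[t_0,\frac12]$. By \eqref{eq:rho3} and \eqref{eq:logp}, we have $\dot p>0$
at every time $t<T$ in $[t_0,1-t_0]$ at which $p=k+1$. Thus $p$ cannot
return to $k+1$ in this range, and the claim follows from \eqref{eq:exit}.

\medskip

\textbf{Step 4.} We finally treat the times $t\ge 1-t_0$. For
$\frac12\le t<T$, the bounds \eqref{eq:speed} and \eqref{eq:rho2} give
$|\dot y|/y\le 1+\rho\le\sqrt{2/(1-t)}$. Hence
\begin{equation}
\label{eq:ylow}
	y(t)\ge e^{-2}\,y(\tfrac12)\qquad\mbox{for }\tfrac12\le t<T.
\end{equation}
Note also that $p\ge k+1$ implies $z\le\max\{0,x-\frac lky\}$, and so
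\begin{equation}
\label{eq:xgrow}
	2(1-t)\,\dot x\ge\min\{x,y\}\qquad\mbox{whenever }p\ge k+1.
\end{equation}

We claim that $x(1-t_0)\ge e^{2l}x(\frac12)$ for small $\delta$. Otherwise,
\eqref{eq:ylow} and $\rho(\frac12)\le 1$ give $\rho\le e^{2l+2}$ on
$[\frac12,1-t_0]$. Then Step 3 and \eqref{eq:xgrow} yield
$$
	2l>\log\frac{x(1-t_0)}{x(\frac12)}\ge
	\frac{e^{-2l-2}}{2}\log\frac{1}{2t_0},
$$
which is false for small $\delta$. This proves the claim.

As $x$ is increasing, it follows that
$p(t)\ge e^{2kl}e^{-2l}p(\frac12)>k+1$ for $1-t_0\le t<T$. Thus $T=1$ by
\eqref{eq:exit}. The right side of \eqref{eq:xgrow} is bounded below by a
positive constant on $[\frac12,1)$, so $x\to\infty$.
\end{proof}

\subsection{A lower bound}

It remains to exclude trajectories along which $y$ tends to zero. Let
$Y(s):=\lim_{t\uparrow T(s)}y(t)$, which is the infimum of $y$ before the
exit time.

\begin{lem}
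\label{lem:lower}
We have $\inf_{s\in J}Y(s)>0$ for every compact interval $J\subset(0,l/k)$.
\end{lem}

\begin{proof}
We first show that $Y(s)>0$. If $T<1$, this holds because $p>1$ at time
$T$. Suppose that $T=1$ and $Y(s)=0$. By Lemma \ref{lem:mono}(\textit{b})
there is a constant $C$ such that, for $t$ near $1$,
$$
	x\le\frac{C}{\sqrt{1-t}},\qquad y\le C\sqrt{1-t}<1.
$$
As $k\le l$, it follows that $p=(xy)^ky^{l-k}$ is bounded. Moreover $p>1$
implies $xy>1$, so that
\begin{equation}
\label{eq:xlow}
	x\ge\frac{1}{C\sqrt{1-t}}.
\end{equation}
Consequently $z=(kx-ly)/(p-1)\ge cx$ for some $c\in(0,1)$ and all $t$ near
$1$. But then \eqref{eq:codazzi} gives $x=O((1-t)^{-(1-c)/2})$, which
contradicts \eqref{eq:xlow}.

It now suffices to show that $Y$ is lower semicontinuous. If $T(s)<1$, the
trajectory crosses $\{F=0\}$ transversally by Lemma
\ref{lem:mono}(\textit{c}), so $T$ and $Y$ are continuous at $s$. If
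$T(s)=1$, fix $t_1<1$. For $s'$ near $s$ we have $T(s')>t_1$, and the value
of $y$ at time $t_1$ depends continuously on $s'$. By \eqref{eq:speed}, the
decrease of $y$ after time $t_1$ is $O(\sqrt{1-t_1})$, uniformly for $s'$
near $s$. Letting $s'\to s$ and then $t_1\to 1$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:saddle}}
\label{sec:proof}

We locate the desired solution between the trajectories of Lemma
\ref{lem:exit} and those of Proposition \ref{prop:escape}. To allow
perturbations of $\Phi_0$, we carry out the argument in a compact square.

\begin{proof}[Proof of Theorem \ref{thm:saddle}]
Choose $0<s_0<s_1<l/k$ so that Proposition \ref{prop:escape} applies to
$s_0$ and Lemma \ref{lem:exit} applies to $s_1$, and let $J:=[s_0,s_1]$.

\medskip

\textbf{Step 1.} We define the square. By Lemma \ref{lem:lower}, there is
$\varepsilon>0$ such that $Y(s)\ge 2\varepsilon$ and $x_0(s)>\varepsilon$
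for all $s\in J$. Choose $\Lambda$ larger than $x_0(s)$ and $y_0(s)$ for all
$s\in J$, and such that $\Lambda^k\varepsilon^l>k+1$. Let
$\mathcal{D}:=(\varepsilon,\Lambda)^2$.

For $\Phi=\Phi_0$, we have $F_y>0$ and $G_x>0$ on the closure of
$\mathcal{D}$, and $F>0$ on its right side
$\{\Lambda\}\times[\varepsilon,\Lambda]$. These inequalities persist for
$\Phi$ near $\Phi_0$. As $G_x>0$, for such $\Phi$ and every $s\in J$ there
is a unique point of $\mathcal{D}$ with $y=y_0(s)$ and $G=0$. It depends
continuously on $(s,\Phi)$, and $V>0$ there. Let $\tau(s,\Phi)$ be the exit
time, relative to this $\mathcal{D}$, of the solution starting at this
point.

Suppose that $\tau<1$. By Lemma \ref{lem:mono}(\textit{a},\textit{c}),
either $y(\tau)=\varepsilon$, or $y(\tau)>\varepsilon$ and exactly one of
the following holds at time $\tau$:
\begin{enumerate}
\item[$(+)$] $x=\Lambda$ and $F>0$, so that $\dot x>0$;
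\item[$(-)$] $x<\Lambda$ and $F=0$, so that $\frac{d}{dt}F<0$.
\end{enumerate}
In both cases the exit is transversal. Hence the pairs $(s,\Phi)$ of type
$(+)$ form an open set, as do those of type $(-)$.

\medskip

\textbf{Step 2.} We show that no trajectory with $s\in J$ exits at
$y=\varepsilon$ when $\Phi$ is close to $\Phi_0$. As $J$ is compact, it
suffices to prove this in a neighborhood of each pair $(s,\Phi_0)$.

The trajectory of $(s,\Phi_0)$ satisfies $y\ge Y(s)\ge 2\varepsilon$ until
its exit time. If $\tau(s,\Phi_0)<1$, it is therefore of type $(+)$ or
$(-)$, and so are all nearby trajectories. If $\tau(s,\Phi_0)=1$, choose
$t_1<1$ with $\Lambda\log(1/t_1)<\varepsilon/2$. Nearby trajectories
satisfy $\tau>t_1$ and $y(t_1)>3\varepsilon/2$. As $|\dot y|\le\Lambda/t$ in
$\mathcal{D}$ by \eqref{eq:speed}, they cannot reach $y=\varepsilon$.

\medskip

\textbf{Step 3.} The pair $(s_0,\Phi_0)$ is of type $(+)$ by Proposition
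\ref{prop:escape}. The pair $(s_1,\Phi_0)$ is of type $(-)$. Indeed, at time
$T(s_1)<1$ we have $F=0$, $y\ge 2\varepsilon$ and $p<k+1$, so the increasing
function $x$ has not yet reached $\Lambda$.

Let $\mathcal{U}$ be a neighborhood of $\Phi_0$ on which the conclusion of
Step 2 holds, and on which $s_0$ and $s_1$ keep their types. Fix
$\Phi\in\mathcal{U}$. The parameters of types $(+)$ and $(-)$ form disjoint
nonempty relatively open subsets of $J$. As $J$ is connected, some $s\in J$
is of neither type. By Step 2, this means that $\tau(s,\Phi)=1$.

The corresponding solution stays in the bounded set $\mathcal{D}$ for $t<1$,
so it is analytic on $[0,1]$ by Lemma \ref{lem:mono}(\textit{d}). Thus
$f=(1-t)x-ty$ is an invariant real analytic function on $S^n$. By Lemma
\ref{lem:eig} and continuity, $\Phi(D^2f)=0$ everywhere, and the eigenvalues
of $D^2f$ are $x$, $z$ and $-y$. These satisfy
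$x,y\in[\varepsilon,\Lambda]$ and $-y\le z\le x$, which gives the remaining
assertions.
\end{proof}

\end{document}
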